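\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3cm,right=3cm,top=3.5cm,bottom=3.5cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbf E}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\nin}{n_{\rm in}}
\newcommand{\Tk}{T_{\rm kin}}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\dv}{div}
\allowdisplaybreaks

\begin{document}

\title[Wave kinetic theory for capillary water waves]{The Wave Kinetic Theory for Three-Dimensional Capillary Water Waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

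\begin{abstract}
We study the three-dimensional capillary water-wave system in infinite depth over a large torus $\T_L^2$, with Gaussian random data of amplitude $\eps=L^{-\gamma}$ and compactly supported spectrum. For every $\gamma>0$ and every small $\delta>0$ we prove that, with high probability, the solution exists up to time $L^{-\delta}\min\{\eps^{-2},L\}$, and that its spectrum follows the three-wave kinetic equation of Zakharov and Filonenko to first order in $t/\Tk$, where $\Tk=\eps^{-2}$. For $\gamma\le\frac12$ this reaches the kinetic time up to an arbitrarily small power. To our knowledge, it is the first derivation of a wave kinetic equation from a water-wave system.

The proof compares the solution with a finite, band-limited tree expansion, following a method introduced by L\"u for the quasilinear MMT equation. The main difficulty is that the nonlinearity has the same order as the dispersion. We overcome it with a wave action adapted to the linearized Hamiltonian, and with an energy inequality for time derivatives whose leading term gains half a derivative.
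\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Wave turbulence theory asserts that the spectrum of a weakly nonlinear random wave field obeys a closed kinetic equation. Two of its founding examples describe the surface of water: Hasselmann's four-wave equation for gravity waves \cite{Has62}, and the three-wave equation of Zakharov and Filonenko for capillary waves \cite{ZF67}. The latter has become a standard testing ground for the theory; see for instance \cite{PZ00}.

Kinetic equations have now been derived rigorously from the nonlinear Schr\"odinger equation and from several other models (Section \ref{sec:lit}). For water waves the problem has remained open; see the discussion in \cite{DIP26}. The system is quasilinear, so each order of the diagram expansion loses derivatives. Deng, Ionescu and Pusateri \cite{DIP25a,DIP25b} constructed long-lived random solutions for two-dimensional gravity waves. Their time scale is shorter than the kinetic time by a fixed power, and they do not derive the kinetic equation. L\"u \cite{Lu26} recently obtained the kinetic expansion for the one-dimensional quasilinear MMT model, by comparing the solution with a finite expansion of compact Fourier support. We take up this comparison method and use it to derive the Zakharov--Filonenko equation from the full free-boundary problem.

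Let $\T_L^2=\R^2/L\mathbb Z^2$. An incompressible, irrotational fluid fills $\{(x,y):x\in\T_L^2,\ y<h(t,x)\}$. The surface tension is one and there is no gravity. In terms of the trace $\psi$ of the velocity potential, the equations read \cite{Zak68,CS93}
\begin{equation}\tag{WW}\label{WW}
\begin{cases}
\partial_th=G(h)\psi,\\[2pt]
\partial_t\psi=\dv\dfrac{\nabla h}{\sqrt{1+|\nabla h|^2}}-\dfrac12|\nabla\psi|^2+\dfrac{(G(h)\psi+\nabla h\cdot\nabla\psi)^2}{2(1+|\nabla h|^2)},
\end{cases}
\end{equation}
where $G(h)$ is the Dirichlet--Neumann operator. We normalize $h$ and $\psi$ to have mean zero, so the second equation is understood modulo constants. The Hamiltonian is
\[
H=\frac12\int\psi\,G(h)\psi\dd x+\int\big(\sqrt{1+|\nabla h|^2}-1\big)\dd x.
\]
We use the variables
\begin{equation}\label{eq:U}
U=\big(|\nabla|^{1/4}h,\ |\nabla|^{-1/4}\psi\big),\qquad z=\frac{U_1+iU_2}{\sqrt2}.
\end{equation}
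The linearization at zero is $i\partial_tz=\omega z$, where $\omega$ is the multiplier with symbol $\omega(k)=|k|^{3/2}$.

The corresponding wave kinetic equation is
\begin{equation}\tag{WKE}\label{WKE}
\partial_tn=\mathcal K(n),\qquad
\mathcal K(n)(k)=\frac1\pi\int_{\R^2}\big[\mathcal R(p,k-p)-2\mathcal R(k,p)\big]\dd p.
\end{equation}
Here $\mathcal R=\Gamma^2\,\mathcal N\,\delta(\Omega)$, with
\begin{align*}
\Omega(p,q)&=\omega(p+q)-\omega(p)-\omega(q),\\
\mathcal N(p,q)&=n(p)n(q)-n(p+q)n(p)-n(p+q)n(q),\\
\Gamma(p,q)&=\frac{\ell(p,q)-\ell(-p-q,p)-\ell(-p-q,q)}{4\sqrt2},\qquad
\ell(p,q)=(p\cdot q+|p||q|)\Big(\frac{|p||q|}{|p+q|}\Big)^{1/4}.
\end{align*}

\subsection{Statement of the results}
Let $\Lambda_L=\frac{2\pi}L\mathbb Z^2\setminus\{0\}$, and write $f=L^{-1}\sum_{k\in\Lambda_L}\widehat f(k)e^{ik\cdot x}$ for functions of mean zero. We consider the random data
\begin{equation}\label{eq:data}
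\widehat z(0,k)=\eps\sqrt{\nin(k)}\,g_k,\qquad k\in\Lambda_L,
\end{equation}
where the $g_k$ are independent standard complex Gaussian variables.

\begin{theorem}\label{thm:main}
Let $\nin\ge0$ be continuous with compact support in $\R^2$. Let $\gamma>0$, $\eps=L^{-\gamma}$, $0<\delta<\min\{\gamma,\frac12\}$ and $A\ge1$, and define
\[
T=L^{-\delta}\min\{\Tk,L\},\qquad \Tk=\eps^{-2}.
\]
For all large $L$ there is an event $E$ of probability at least $1-L^{-A}$ on which \eqref{WW}, \eqref{eq:data} has a unique solution $U\in C([0,T];H^{10}(\T_L^2))$. This solution satisfies
\begin{equation}\label{eq:small}
\sup_{t\in[0,T]}\big(\|h(t)\|_{W^{2,\infty}}+\|\psi(t)\|_{W^{2,\infty}}\big)\le L^\delta\eps.
\end{equation}
Moreover, as $L\to\infty$,
\begin{equation}\label{eq:kin}
\eps^{-2}\,\E\big[\mathbf 1_E|\widehat z(t,k)|^2\big]=\nin(k)+\frac t{\Tk}\mathcal K(\nin)(k)+o\Big(\frac t{\Tk}\Big),
\end{equation}
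uniformly in $k\in\Lambda_L$ and $L^\delta\le t\le T$.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item For $\gamma\le\frac12$ we have $T=L^{-\delta}\Tk$. This is the range of times obtained for semilinear equations in \cite{DH21,CG25,ACG25}. We do not reach a fixed multiple of $\Tk$, and we do not treat spectra of unbounded support.
\item The existence statement is itself new. The energy of the data is of order $\eps^2L^2$, which tends to infinity when $\gamma<1$, and the usual cubic energy inequality only reaches times of order $\eps^{-1}$.
\item The restriction $T\ll L$ allows us to replace lattice sums by integrals without number theory. No well-posedness theory for \eqref{WKE} is used.
\end{enumerate}
\end{remark}

The proof has a probabilistic and a deterministic part. Write \eqref{WW} as
\[
\partial_tU=JF(U),\qquad F=\nabla_UH,\qquad J=\begin{pmatrix}0&1\\-1&0\end{pmatrix},
\]
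and set $\nn U=\|h\|_{L^\infty}+\|\psi\|_{L^\infty}$, with $h,\psi$ associated to $U$ by \eqref{eq:U}. Fix $N\ge2$, independent of $L$. Let $V$ be the Taylor polynomial of degree $N+1$ in $\eps$ of the formal solution with data \eqref{eq:data}, and let
\[
r=\partial_tV-JF(V)
\]
be its residual. Throughout, $\partial^\beta$ is a space-time derivative, and
\begin{equation}\label{eq:param}
\theta=\delta/10,\qquad \mu=L^\theta\eps,\qquad \lambda=\mu\sqrt T,\qquad\text{so that}\quad \mu\le\lambda\le L^{-4\theta}.
\end{equation}
The letter $C$ in $L^C$ always denotes an absolute constant. In particular, \emph{it does not depend on $N$}. An event has \emph{overwhelming probability} if the probability of its complement decays faster than every power of $L$.

\begin{theorem}\label{thm:random}
With overwhelming probability, for $t\in[0,T]$ and $|\beta|\le100$,
\begin{equation}\label{eq:V}
\nn{\partial^\beta V}\lesssim\mu,\qquad
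\nn{\partial_tV-J\omega V}\lesssim\mu^2,\qquad
\|\partial^\beta r\|_{L^2}\le L^C\lambda^N.
\end{equation}
Moreover, \eqref{eq:kin} holds with $\mathbf 1_E|\widehat z|^2$ replaced by $|\widehat z_V|^2$, where $z_V$ is the complex amplitude of $V$.
\end{theorem}

The solution will be obtained as a limit of the Galerkin approximations
\begin{equation}\label{eq:gal}
\partial_tU=JP_{\le M}F(U),\qquad U(0)=V(0),
\end{equation}
where $P_{\le M}$ is the projection onto frequencies $0<|k|\le M$. We take $M$ so large that $P_{\le M}V=V$. For $W=U-V$ we put
\[
m_j(t)=\sup_{0\le t'\le t}\ \sum_{|\beta|\le j}\|\partial^\beta W(t')\|_{H^{3/4}}.
\]

\begin{theorem}\label{thm:energy}
There are absolute constants $C_1,C_2$ with the following property. Let $N$ be large in terms of $\delta$, let $L$ be large, and assume \eqref{eq:V}. Then $m_{10}(0)\le L^{C_2}\lambda^N$. If the solution of \eqref{eq:gal} exists on $[0,t]\subset[0,T]$ and $m_{10}(t)\le L^{-C_1}$, then, uniformly in $M$,
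\[
m_{10}(t)\le L^{C_2}\Big(\sup_{[0,t]}\|W\|_{L^2}+\lambda^N\Big).
\]
\end{theorem}

\subsection{Further relevant literature}\label{sec:lit}
For the cubic Schr\"odinger equation, Lukkarinen and Spohn \cite{LS11} treated equilibrium correlations on the lattice. Out of equilibrium, the first kinetic correction was identified in \cite{BGHS21}, and times $\Tk^{1-}$ were reached in \cite{DH21,CG25}. Deng and Hani \cite{DH23a,DH23b} then reached the kinetic time and the full lifespan of the kinetic equation. Three-wave kinetic equations have been derived for a quadratic semilinear model \cite{ACG25} and for a KdV-type equation with noise \cite{ST21}. For one-dimensional models we refer to \cite{Vas24,VW26,Lu26}.

For water waves on large tori, the results of \cite{DIP25a,DIP25b} give existence up to time $\eps^{-8/3+}$, while the kinetic time for gravity waves is $\eps^{-4}$. Kinetic equations for water waves are studied in their own right in \cite{NT18,DIP26}. In three dimensions with surface tension, small localized data give global solutions \cite{GMS15,DIPP17}. For gravity-capillary waves on a fixed torus, lifespans $\eps^{-5/3+}$ and $\eps^{-2}$ are obtained in \cite{IP19} and \cite{FMM26} respectively. These results require small total energy, so they do not cover the data \eqref{eq:data} with $\gamma<1$.

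\subsection{Ideas of proof}

\subsubsection{Propagation of randomness}
The expansion has vertices of every degree. Each leg of a vertex carries a factor $\omega(k)^{1/2}$, and this compensates for the degeneracy of the resonance function at small momentum transfer. Since $\eps^2T\ll1$, no renormalization is needed. We count decorations one vertex at a time, in the spirit of \cite{LS11,CG25,DH21}.

\subsubsection{Energy estimate}
The Hessian $S(U)$ of $H$ is a bounded form on $H^{3/4}$. Its part linear in $U$ is of lower order by half a derivative. We differentiate the equation in time, as in \cite{RT11}, so that the only top-order error is $\partial_tS$. This error is the sum of a term of size $\mu^2$, which is harmless on $[0,T]$, and a term which gains half a derivative. Interpolation then bounds high norms by the $L^2$ norm with a polynomial loss. This use of a derivative gain follows \cite{Lu26}; a related argument for semilinear equations appears in \cite{BFG20,BBGI25}.

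\subsubsection{Bootstrap argument}
The $L^2$ estimate for $W$ follows the scheme of \cite[Section 10]{Lu26}. Because $V$ is band-limited, low frequencies of $W$ can be controlled by a finite random expansion of the linearized flow. At high frequencies, the interactions which change the $L^2$ norm are nonresonant. We modify both steps.
\begin{enumerate}
\item At low frequencies we pair $W$ with the derivative of $V$ with respect to its data, and use the symplectic structure. This replaces the truncated equation and the flower trees of \cite{Lu26}.
\item In \cite{Lu26} the linearized perturbation has less than half the order of the dispersion, so one normal form step loses no derivatives. Here the two orders are equal. We first replace the $L^2$ norm by a quadratic form which is exactly conserved when $V$ is frozen in time, in the spirit of adiabatic theory \cite{Kat50}. The normal form is then applied to the time derivative of this form, which is a bounded operator.
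\end{enumerate}

\subsection{Organization of the paper}
Section \ref{sec:pre} contains the estimates on the Hamiltonian. The tree expansion is set up in Section \ref{sec:tree} and estimated in Section \ref{sec:couple}. Theorems \ref{thm:random} and \ref{thm:energy} are proved in Sections \ref{sec:random} and \ref{sec:energy}. Section \ref{sec:main} contains the $L^2$ estimates and the proof of Theorem \ref{thm:main}.

\section{Preliminaries}\label{sec:pre}

\subsection{Function spaces}
We write $\|\cdot\|_s$ for the norm of $H^s(\T_L^2)$ and $\la\cdot,\cdot\ra$ for the real $L^2$ pairing, extended bilinearly. Sobolev embeddings hold uniformly in $L\ge1$. Since $|k|\ge2\pi/L$, negative powers of $|\nabla|$ cost only powers of $L$. Implicit constants may depend on $\nin,\gamma,\delta,N$ and on fixed frequency bounds, but not on $L$ or $M$. We take $L$ large, so that they can be absorbed into $L^C$.

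Let $X_D$ be the space of complex $U$ with frequencies in $0<|k|\le D$, with norm $\nn\cdot$. If $\chi\in C_c^\infty(\R^2)$, then $|\xi|\chi(\xi)$ has an integrable inverse Fourier transform. Hence $\nabla$ and $|\nabla|$ are bounded in $L^\infty$ on functions with frequencies $|k|\le D$, uniformly in $L$. In particular $J\omega$, which acts by $(h,\psi)\mapsto(|\nabla|\psi,\Delta h)$, is bounded on $X_D$. Also $\|U\|_5\lesssim L^{5/4}\nn U$ on $X_D$. For complex $h$, the symbol $|\nabla h|^2$ means $\nabla h\cdot\nabla h$.

\subsection{The Dirichlet--Neumann operator}
\begin{lemma}\label{lem:DN}
There is an absolute $c_0>0$ such that $G(h)$ extends holomorphically to $\|\nabla h\|_{W^{3,\infty}}<c_0$, and
\[
\big\||\nabla|^{-1/2}G(h)|\nabla|^{-1/2}-I\big\|_{H^m\to H^m}\lesssim\|\nabla h\|_{W^{m,\infty}},\qquad m=0,3.
\]
\end{lemma}

\begin{proof}
After the change of variables $y\mapsto y-h(x)$, Dirichlet's principle gives
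\[
\la G(h)\psi,\psi\ra=\min_{\phi|_{y=0}=\psi}\int_{y<0}(I+\mathsf b)\nabla_{x,y}\phi\cdot\nabla_{x,y}\phi,\qquad
\mathsf b=\begin{pmatrix}0&-\nabla h\\-\nabla h^T&|\nabla h|^2\end{pmatrix}.
\]
The map $\mathcal Ef=\nabla_{x,y}e^{y|\nabla|}|\nabla|^{-1/2}f$ is an isometry from mean-zero $L^2$ functions into $L^2(\{y<0\})$. Let $\mathbb P$ be the orthogonal projection onto gradients of functions vanishing at $y=0$, so that $\mathbb P\mathcal E=0$. For $f=|\nabla|^{1/2}\psi$, the minimizer is characterized by $\nabla_{x,y}\phi-\mathcal Ef\in\operatorname{Ran}\mathbb P$ and $\mathbb P(I+\mathsf b)\nabla_{x,y}\phi=0$. Thus $\nabla_{x,y}\phi=(I+\mathbb P\mathsf b)^{-1}\mathcal Ef$, and
\begin{equation}\label{eq:DN}
|\nabla|^{-1/2}G(h)|\nabla|^{-1/2}=I+\mathcal E^*\mathsf b\,(I+\mathbb P\mathsf b)^{-1}\mathcal E.
\end{equation}
Both $\mathcal E$ and $\mathbb P$ commute with translations in $x$. The Neumann series therefore converges on $L^2_yH^m_x$.
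\end{proof}

Let $G_n(h)$ be the term of degree $n$ in $G(h)$. Applying $G(h)$ to the trace of $e^{y|\nabla|}f$ gives $G_0=|\nabla|$ and the Craig--Sulem recursion \cite{CS93}
\begin{equation}\label{eq:CS}
\sum_{j=0}^nG_{n-j}(h)\Big(\frac{h^j}{j!}|\nabla|^jf\Big)=\frac{h^n}{n!}|\nabla|^{n+1}f-\frac{h^{n-1}}{(n-1)!}\nabla h\cdot\nabla|\nabla|^{n-1}f,\qquad n\ge1.
\end{equation}
In particular $G_1(h)=-\dv(h\nabla\,\cdot\,)-|\nabla|h|\nabla|$.

\subsection{The Hessian of the Hamiltonian}
Let $S(U)=dF(U)$, a symmetric operator. We denote by $F_m$ and $S_m$ the terms of degree $m$ in $F$ and $S$, and also the associated symmetric multilinear maps. Thus $F_1=S_0=\omega$. Put
\[
B=\frac{G(h)\psi+\nabla h\cdot\nabla\psi}{1+|\nabla h|^2},\qquad v=\nabla\psi-B\nabla h,\qquad
\mathsf a=\frac{(1+|\nabla h|^2)I-\nabla h\otimes\nabla h}{(1+|\nabla h|^2)^{3/2}}.
\]
We recall the shape derivative formula $dG(h)[h']\psi=-G(h)(Bh')-\dv(vh')$; see \cite{Lan13}. If $W$ corresponds to $(h',\psi')$ under \eqref{eq:U}, it gives
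\begin{equation}\label{eq:hess}
\la S(U)W,W\ra=\big\la G(h)(\psi'-Bh'),\psi'-Bh'\big\ra+\int\Big(\mathsf a\nabla h'\cdot\nabla h'+2h'v\cdot\nabla\psi'+B(\dv v)h'^2\Big)\dd x.
\end{equation}
Let $\mathcal O$ be the set of complex $U\in H^5$ with $\|\nabla h\|_{W^{3,\infty}}<c_0$ and $\|U\|_5<L^2$.

\begin{lemma}\label{lem:hol}
The maps $F:\mathcal O\to L^2$ and $S:\mathcal O\to\mathcal L(H^{3/4},H^{-3/4})$ are holomorphic and bounded by $L^C$. If $U\in\mathcal O$ is at distance $\gtrsim1$ from $\partial\mathcal O$, then for every $p\ge1$,
\begin{align}
\|d^pF(U)[U_1,\dots,U_p]\|_0&\lesssim L^C\prod_{i=1}^p\|U_i\|_5,\label{eq:F0}\\
\|d^pF(U)[U_1,\dots,U_p]\|_{-3/4}&\lesssim L^C\|U_1\|_{3/4}\prod_{i=2}^p\|U_i\|_5.\label{eq:F1}
\end{align}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:DN}, the functions $G(h)\psi$, $B$ and $v$ are holomorphic on $\mathcal O$ with values in $H^{5/2}\subset W^{1,\infty}$, and are $O(L^2)$ there. The claim on $F$ follows from \eqref{WW}. The claim on $S$ follows from \eqref{eq:hess}, after integrating $h'v\cdot\nabla\psi'$ by parts, because $\|h'\|_1+\|\psi'\|_{1/2}\lesssim L^{1/4}\|W\|_{3/4}$. Cauchy's inequalities give the rest.
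\end{proof}

A ball of $X_D$ about zero, with radius independent of $L$, lies in $\mathcal O$. Hence the Taylor coefficients of $F$ and $S$ on $X_D$ are $O(L^C)$, with $C$ independent of their degree. The next lemma gives bounds without this loss. Define
\[
K(U)=\omega^{-1/2}P_{>1}\big(S(U)-\omega\big)P_{>1}\omega^{-1/2},\qquad P_{>1}=I-P_{\le1}.
\]

\begin{lemma}\label{lem:band}
Fix $D$, and let $L$ be large.
\begin{enumerate}
\item Each $JF_m$ is bounded from $X_D^m$ to $X_{mD}$, uniformly in $L$.
\item On the ball $\nn U<L^{-\theta}$ of $X_D$, the map $K$ is holomorphic with values in $\mathcal L(L^2)$, and $\|K(U)\|\lesssim\nn U$. Hence $\|dK\|\lesssim1$ and $\|d^2K\|\lesssim L^\theta$ on the ball of half this radius.
\item For $U\in X_D$ we have $|\la S_1(U)W,W\ra|\le L^C\nn U\,\|W\|_{3/4}\|W\|_{1/4}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By \eqref{eq:CS}, each homogeneous term in \eqref{WW} is built from $h,\psi$ using products, $\nabla$, $|\nabla|$ and subtraction of the mean. These operations are bounded in $L^\infty$ on band-limited functions.

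(2) For the same reason, $\|G_n(h)\psi\|_{W^{1,\infty}}\lesssim\nn U^{n+1}$. Choose $n_0>2/\theta$. By Cauchy's inequalities,
\[
\Big\|\sum_{n\ge n_0}G_n(h)\psi\Big\|_{5/2}\lesssim L^2\nn U^{n_0+1}\le\nn U.
\]
Thus $\|B\|_{W^{1,\infty}}+\|v\|_{W^{1,\infty}}\lesssim\nn U$. By \eqref{eq:hess} and Lemma \ref{lem:DN}, the form $S(U)-\omega$ has norm $O(\nn U)$ on pairs $(h',\psi')\in H^1\times H^{1/2}$. If $W=P_{>1}W$, the norm of this pair is comparable to $\|\omega^{1/2}W\|_0$.

(3) We have
\[
\la S_1(U)W,W\ra=\la G_1(h)\psi',\psi'\ra+2\int h'\big(\nabla\psi\cdot\nabla\psi'-|\nabla|\psi\,|\nabla|\psi'\big)\dd x.
\]
The integral is $O(\nn U\|h'\|_{1/2}\|\psi'\|_{1/2})$. The symbol of $G_1$ between frequencies $\xi,\xi'$ is $\xi\cdot\xi'-|\xi||\xi'|$, whose modulus is at most $\frac12|\xi-\xi'|^2$. So the first term is at most $L^C\nn U\|\psi'\|_0^2$. Finally, $\|h'\|_{1/2}+\|\psi'\|_0\lesssim L^{1/4}\|W\|_{1/4}$.
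\end{proof}

\section{Tree Expansions}\label{sec:tree}

\subsection{First reductions}
Write $z_k^+=\widehat z(k)$ and $z_k^-=\overline{\widehat z(k)}$. By translation invariance, the term of degree $n$ in $H$ is
\[
H_n=L^{2-n}\sum_{\iota_1k_1+\dots+\iota_nk_n=0}\mathsf h^{\iota_1\dots\iota_n}_{k_1\dots k_n}\,z_{k_1}^{\iota_1}\cdots z_{k_n}^{\iota_n},
\]
with symmetric coefficients. By \eqref{eq:DN}, this form is bounded by placing two factors $\nabla h$ or $|\nabla|^{1/2}\psi$ in $L^2$, and the remaining factors $\nabla h$ in $L^\infty$. Testing on plane waves gives
\begin{equation}\label{eq:coef}
\big|\mathsf h^{\iota_1\dots\iota_n}_{k_1\dots k_n}\big|\lesssim\prod_{j=1}^n\omega(k_j)^{1/2}.
\end{equation}
Substituting \eqref{eq:U} into $H_3=\frac12\int h\big(|\nabla\psi|^2-(|\nabla|\psi)^2\big)$, we find
\begin{equation}\label{eq:H3}
H_3=\frac1L\sum_{p,q}\Gamma(p,q)\,z_{p+q}^-z_p^+z_q^++\frac1L\sum_{p,q}\mathsf h^{+++}_{p,q,-p-q}\,z_p^+z_q^+z_{-p-q}^++\text{c.c.}
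\end{equation}
By \eqref{eq:coef}, $\Gamma$ extends continuously to $\R^2\times\R^2$, and it vanishes when $p$, $q$ or $p+q$ does.

The profile $a_k=\eps^{-1}e^{it\omega(k)}z_k^+$ formally solves
\begin{equation}\label{eq:a}
i\partial_ta_k=\sum_{m\ge2}(m+1)\Big(\frac\eps L\Big)^{m-1}\sum_{\iota_1k_1+\dots+\iota_mk_m=k}
\mathsf h^{-\,\iota_1\dots\iota_m}_{k\,k_1\dots k_m}\,e^{it(\omega(k)-\sum_j\iota_j\omega(k_j))}\prod_{j=1}^ma_{k_j}^{\iota_j}.
\end{equation}
Let $a=\sum_{n\ge0}\eps^na^{(n)}$ be the formal solution with $a_k(0)=\sqrt{\nin(k)}g_k$.

\subsection{The tree expansion}
A \emph{tree} $\mathcal T$ is a finite rooted ordered tree in which every branching node has at least two children. Each node $\mathfrak n$ has a sign $\iota_{\mathfrak n}$, and the root has sign $+$. The \emph{order} of $\mathcal T$ is its number of leaves minus one. A \emph{$k$-decoration} assigns $k_{\mathfrak n}\in\Lambda_L$ to each node, with the value $k$ at the root, so that $\iota_{\mathfrak n}k_{\mathfrak n}=\sum_{\mathfrak n'}\iota_{\mathfrak n'}k_{\mathfrak n'}$ at each branching node. Here and below, $\mathfrak n'$ runs over the children of $\mathfrak n$. Set $\mathcal I_{\mathfrak n}=1$ at leaves, and at branching nodes set
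\[
\Omega_{\mathfrak n}=\iota_{\mathfrak n}\omega(k_{\mathfrak n})-\sum_{\mathfrak n'}\iota_{\mathfrak n'}\omega(k_{\mathfrak n'}),\qquad
\mathcal I_{\mathfrak n}(t)=\int_0^te^{is\Omega_{\mathfrak n}}\prod_{\mathfrak n'}\mathcal I_{\mathfrak n'}(s)\dd s.
\]
Iterating \eqref{eq:a}, we see that $a_k^{(n)}$ is the sum, over the finitely many trees of order $n$, of
\begin{equation}\label{eq:tree}
a_k^{\mathcal T}(t)=L^{-n}\sum_{k\text{-decorations}}\mathcal I_{\rm root}(t)\prod_{\mathfrak n\text{ branching}}c_{\mathfrak n}\prod_{\mathfrak l\text{ leaf}}a_{k_{\mathfrak l}}^{\iota_{\mathfrak l}}(0),
\end{equation}
where $|c_{\mathfrak n}|\lesssim\omega(k_{\mathfrak n})^{1/2}\prod_{\mathfrak n'}\omega(k_{\mathfrak n'})^{1/2}$.

Let $V_n$ be the function with complex amplitude $\eps^{n+1}e^{-it\omega(k)}a_k^{(n)}$, so that $V=\sum_{n=0}^NV_n$. Fix $R\ge1$ with $\operatorname{supp}\nin\subset\{|k|\le R\}$. Then $V(t)\in X_D$, where from now on $D=(N+1)R$.

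\subsection{Statement of the main estimate}
\begin{proposition}\label{prop:tree}
Let $\mathcal T$ have order $n$, and let $1\le\tau\le L$. For $0\le t\le\tau$ and $k\in\Lambda_L$,
\[
\E|a_k^{\mathcal T}(t)|^2\lesssim\tau^n(\log L)^{2n}.
\]
The same bound holds if, at one leaf, $a_k(0)$ is replaced by $\mathbf 1_{|k|\le D'}g_k'$, where $D'$ is fixed and $(g_k')$ is an independent copy of $(g_k)$.
\end{proposition}

\section{Estimates on Couples}\label{sec:couple}

\subsection{The counting estimate}
\begin{lemma}\label{lem:count}
Fix $D'$. For $0<|p|\le D'$, $c\in\R$, $\eta>0$ and either sign, the set
\[
\{\xi\in\R^2:\ |\xi|\le D',\ |\omega(\xi)\pm\omega(\xi-p)-c|\le\eta\}
\]
has measure $O(\eta/|p|)$. If $\eta\gtrsim1/L$, it contains $O(L^2\eta/|p|)$ points of $\Lambda_L$.
\end{lemma}

\begin{proof}
The function $\omega$ is $C^1$, and its Hessian is at least $\frac34|\xi|^{-1/2}$. So on bounded sets
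\[
(\nabla\omega(\xi)-\nabla\omega(\xi'))\cdot(\xi-\xi')\gtrsim|\xi-\xi'|^2.
\]
For the minus sign, the derivative of the phase in the direction $p/|p|$ is therefore $\gtrsim|p|$. For the plus sign, use polar coordinates centered at $p/2$. The radial derivative at radius $\rho$ is $\gtrsim\rho$, so the measure is $O(\eta)$. Finally, the phase is Lipschitz. The lattice cell of each counted point thus lies in a set of the same form, with $\eta$ replaced by $\eta+O(1/L)$.
\end{proof}

\subsection{The integral estimate}
The next lemma is a version of estimates in \cite{DH21,Lu26}. Given $d_{\mathfrak n}\in\{0,1\}$ at each branching node, define $q_{\mathfrak n}=\Omega_{\mathfrak n}+\sum d_{\mathfrak n'}q_{\mathfrak n'}$, where the sum is over the branching children of $\mathfrak n$.

\begin{lemma}\label{lem:time}
For $0\le t\le\tau$ we have $|\mathcal I_{\rm root}(t)|\lesssim\sum_d\prod_{\mathfrak n\text{ \rm branching}}\tau\la\tau q_{\mathfrak n}\ra^{-1}$.
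\end{lemma}

\begin{proof}
The norm $[f]=\sup_{[0,\tau]}(|f|+\tau|f'|)$ is submultiplicative. For real $q$ we can write
\[
\int_0^te^{iqs}f(s)\dd s=e^{iqt}f_1(t)+f_0(t),\qquad [f_0]+[f_1]\lesssim\tau\la\tau q\ra^{-1}[f].
\]
Indeed, take $f_1=0$ if $|\tau q|\le1$. Otherwise take $f_1=f/(iq)$ and integrate by parts. Apply this at each branching node, starting from the leaves.
\end{proof}

\subsection{Bounds on couples}
\begin{proof}[Proof of Proposition \ref{prop:tree}]
We may assume $n\ge1$. By Wick's formula, the second moment is a finite sum over pairings of the leaves of $\mathcal T$ and its conjugate. Paired leaves have equal frequencies and opposite signs. Each pair contributes a bounded factor, and all frequencies are $O(1)$. This covers both versions of the statement.

Fix a pairing. Form the graph $\mathbb M$ whose vertices are the branching nodes of the two trees. Its edges are the parent-child links between branching nodes, together with the pairs of leaves; loops are allowed. Each root also has an external leg with frequency $k$. If $\mathbb M$ were disconnected, the leaves of $\mathcal T$ would be paired among themselves, forcing $k=0$. So we may assume that $\mathbb M$ is connected.

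Let $\mathbb M$ have $\nu$ vertices, with degrees $b_1,\dots,b_\nu\ge3$, counting external legs. Then $\sum_i(b_i-2)=2n$. Hence $\nu\le2n$, the graph has $n+\nu-1$ edges, and its cycle rank is $n$.

Apply Lemma \ref{lem:time} to both trees and fix $d$. Sort the decorations by the integer parts of the numbers $\tau q_{\mathfrak n}=O(L)$. In each class, every $\Omega_{\mathfrak n}$ lies in a fixed interval of length $O(1/\tau)$. The contribution of the pairing is therefore at most a constant times
\begin{equation}\label{eq:couple}
L^{-2n}(\tau\log L)^\nu\ \sup\ \sum\omega(k)\prod_{e\text{ edge}}\omega(k_e).
\end{equation}
Here the supremum is over such intervals, and the sum is over the decorations which respect them.

\emph{Ordering the vertices.} Number the vertices so that the first is a root and each later vertex is adjacent to an earlier one. Let $\mathbb M_i$ be the subgraph induced on the vertices $i,\dots,\nu$. Suppose that vertex $i$ has $s_i$ loops, and $e_i$ edges to $\mathbb M_{i+1}$ which meet $c_i$ of its components. Then $f_i=s_i+e_i-c_i$ is the difference of the cycle ranks of $\mathbb M_i$ and $\mathbb M_{i+1}$. Thus $\sum_if_i=n$.

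At step $i$ we choose the frequencies on these $s_i+e_i$ edges; all edges at earlier vertices are already fixed. Summing the momentum relations over a component of $\mathbb M_{i+1}$ determines the total momentum that it receives from vertex $i$. So there are $O(L^{2f_i})$ choices.

At least one leg of vertex $i$ is already fixed, so $2s_i+e_i\le b_i-1$. If $e_i\ge1$, then $f_i\le b_i-2-s_i$. If $e_i=0$, then $f_i\le(b_i-1)/2\le b_i-2$, and $f_i=b_i-2$ only if $b_i=3$ and $s_i=1$. In that case the third leg has frequency zero, and there is no decoration.

Hence we may assume that $f_i\le b_i-2$, with equality only if $s_i=0$, $e_i=b_i-1$ and $c_i=1$. Call vertex $i$ \emph{full} when equality holds. The number of full vertices is at least
\[
\sum_i(f_i-b_i+3)=\nu-n.
\]

\emph{The gain at a full vertex.} Let $p$ be the frequency of its unique fixed leg. If $b_i=3$, Lemma \ref{lem:count} leaves $O(L^2\tau^{-1}|p|^{-1})$ choices. We absorb $|p|^{-1}$ with the factor $\omega(p)$ in \eqref{eq:couple}. Each such factor is used at most once: $\omega(k)$ at the first vertex, and $\omega(k_e)$ at the later endpoint of $e$.

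If $b_i\ge4$, first choose all but three of the new frequencies. The next one determines the total momentum $p'$ of the last two, injectively. By Lemma \ref{lem:count}, the number of choices for these three is
\[
\lesssim L^2+\sum_{0<|p'|\lesssim1}\frac{L^2}{\tau|p'|}\lesssim\frac{L^4}\tau.
\]

So each full vertex contributes $O(L^{2f_i}/\tau)$. The sum in \eqref{eq:couple} is therefore $O(L^{2n}\tau^{n-\nu})$, which proves the proposition.
\end{proof}

\section{Proof of Theorem \ref{thm:random}}\label{sec:random}

\subsection{The pathwise bounds and the residual}
We use Gaussian hypercontractivity \cite[Chapters 5--6]{Jan97}: if $Y$ is a polynomial of degree at most $n$ in Gaussian variables, with values in a Hilbert space, then
\begin{equation}\label{eq:hyper}
\mathbf P\big(\|Y\|>\kappa(\E\|Y\|^2)^{1/2}\big)\lesssim_n\exp(-c_n\kappa^{2/n}),\qquad\kappa\ge1.
\end{equation}
Let $(h_n,\psi_n)$ correspond to $V_n$. Its law is translation invariant, so distinct Fourier coefficients are orthogonal in $L^2(\mathbf P)$. Since $L^{-2}\sum_{0<|k|\le D}|k|^{-1/2}\lesssim1$, Proposition \ref{prop:tree} gives
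\[
\E\big(|h_n(t,x)|^2+|\psi_n(t,x)|^2\big)\lesssim\eps^{2n+2}T^n(\log L)^{2n}.
\]
On the event $\max_{|k|\le R}|g_k|\le L$, the Lipschitz constants of $h_n,\psi_n$ in $(t,x)$ are polynomial in $L$. Apply \eqref{eq:hyper} with $\kappa=L^{\theta/2}$ on a sufficiently fine net of polynomial cardinality. With overwhelming probability we obtain
\begin{equation}\label{eq:Vn}
\sup_{[0,T]}\nn{V_n}\le\mu\lambda^n,\qquad 0\le n\le N.
\end{equation}

The functions $V_n$ satisfy
\[
\partial_tV_n=J\omega V_n+\sum_{m\ge2}\ \sum_{\sum_i(n_i+1)=n+1}JF_m(V_{n_1},\dots,V_{n_m}).
\]
By Lemma \ref{lem:band}(1) and \eqref{eq:Vn}, the double sum is $O(\mu^2\lambda^{n-1})$ in $X_D$ for $n\ge1$. This proves the second bound in \eqref{eq:V}. Differentiating repeatedly gives $\nn{\partial^\beta V_n}\lesssim\mu\lambda^n$, and hence the first bound.

The residual $r$ consists of two parts. One is a finite sum of terms $-JF_m(V_{n_1},\dots,V_{n_m})$ with $m\le N+1$ and $\sum_i(n_i+1)>N+1$. The other is the Taylor remainder of $-JF$ after degree $N+1$, evaluated at $V$. By Lemma \ref{lem:hol} and Cauchy's inequalities on $X_D$, both parts and their derivatives $\partial^\beta$ are $O(L^C\lambda^{N+2})$ in $L^2$. This completes the proof of \eqref{eq:V}.

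\subsection{The linearized flow}
We record a second consequence of Proposition \ref{prop:tree}, for use in Section \ref{sec:main}.

\begin{proposition}\label{prop:Phi}
Fix $D_1$ and let $D_2=D_1+NR$. With overwhelming probability there are real operators $\Phi(t)$, which move frequencies by at most $NR$, such that on $[0,T]$
\begin{align}
\|\Phi P_{\le D_2}\|_{L^2\to L^2}&\le L^C,\label{eq:Phi1}\\
\|(\partial_t\Phi-JS(V)\Phi)P_{\le D_2}\|_{L^2\to H^{-3/4}}&\le L^C\lambda^N,\label{eq:Phi2}\\
\|(\Phi J\Phi^TJ+I)P_{\le D_1}\|_{L^2\to L^2}&\le L^C\lambda^N.\label{eq:Phi3}
\end{align}
\end{proposition}

\begin{proof}
The function $V_n(t)$ is a homogeneous polynomial of degree $n+1$ in $U(0)$. Let $\Phi_n(t)$ be its differential at the datum \eqref{eq:data}, and put $\Phi=\sum_{n\le N}\Phi_n$. The operator $\Phi_n$ has degree $n$ in $\eps$ and moves frequencies by at most $nR$.

The squared Hilbert--Schmidt norm of $\Phi_nP_{\le D_2}$ is comparable to the mean of $\|\Phi_nU'\|_0^2$ over $g'$, where $U'$ has complex amplitude $\mathbf 1_{|k|\le D_2}g_k'$. By the second part of Proposition \ref{prop:tree}, its expectation is $O(L^2\eps^{2n}T^n(\log L)^{2n})$. Arguing as for \eqref{eq:Vn}, we get
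\begin{equation}\label{eq:Phin}
\sup_{[0,T]}\|\Phi_nP_{\le D_2}\|_{L^2\to L^2}\le L^2\lambda^n
\end{equation}
with overwhelming probability. This gives \eqref{eq:Phi1}.

As a formal series in $\eps$, $\Psi=\sum_{n\ge0}\Phi_n$ solves $\partial_t\Psi=JS(\sum_{n\ge0}V_n)\Psi$ with $\Psi(0)=I$. So the terms of degree at most $N$ cancel in \eqref{eq:Phi2}. The others are bounded by \eqref{eq:Vn}, \eqref{eq:Phin} and Lemma \ref{lem:hol}, as for $r$.

Since $S$ is symmetric, $\Psi^TJ\Psi=J$. The coefficients of $\Psi$ are banded matrices and $\Phi_0=e^{tJ\omega}$ is invertible, so $\Psi$ is invertible as a formal series. Its left inverse $-J\Psi^TJ$ is thus also a right inverse. Therefore
\[
\Phi J\Phi^TJ+I=\sum_{n,n'\le N,\ n+n'>N}\Phi_nJ\Phi_{n'}^TJ.
\]
As $\Phi_{n'}^TP_{\le D_1}=(\Phi_{n'}P_{\le D_2})^TP_{\le D_1}$, the bound \eqref{eq:Phi3} follows from \eqref{eq:Phin}.
\end{proof}

\subsection{The low-order terms}
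Let $L^\delta\le t\le T$. Expand
\[
\eps^{-2}\E|\widehat z_V(t,k)|^2=\sum_{n,n'\le N}\eps^{n+n'}\E\big[a_k^{(n)}\overline{a_k^{(n')}}\big].
\]
The term of degree zero is $\nin(k)$. Terms of odd degree vanish by the symmetry $g\mapsto-g$. By Proposition \ref{prop:tree} with $\tau=t$, the terms of degree at least four contribute $O(\eps^4t^2(\log L)^4)=o(\eps^2t)$. It remains to compute the coefficient $\mathscr S(t,k)$ of $\eps^2$.

Let $\{f,f'\}=-i\sum_k(\partial_{a_k}f\,\partial_{\bar a_k}f'-\partial_{\bar a_k}f\,\partial_{a_k}f')$, and let $H_n(t)$ be $H_n$ composed with the linear flow. Two applications of Duhamel's formula give
\[
\mathscr S(t,k)=\int_0^t\E\{|a_k|^2,H_4(t_1)\}\dd t_1+\int_0^t\!\!\int_0^{t_1}\E\big\{\{|a_k|^2,H_3(t_1)\},H_3(t_2)\big\}\dd t_2\dd t_1,
\]
where the brackets are evaluated at the initial datum. Its law is invariant under rotating the phase of any one mode. So the first term vanishes. In the second, a monomial of $H_3$ can only contribute together with its conjugate, since no monomial of $H_3$ contains both $a_p$ and $\bar a_p$.

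For $p\ne q$, the monomial $\mathsf m=\bar a_{p+q}a_pa_q$ has coefficient $2L^{-1}\Gamma(p,q)e^{it\Omega(p,q)}$ in $H_3(t)$. Moreover,
\[
\{|a_{p+q}|^2,\mathsf m\}=-i\mathsf m,\qquad \{|a_p|^2,\mathsf m\}=i\mathsf m,\qquad \E\{\mathsf m,\bar{\mathsf m}\}=i\mathcal N(p,q),
\]
with $\mathcal N$ formed from $\nin$. The time integration produces $t^2\varphi(t\Omega)$, where $\varphi(x)=2(1-\cos x)/x^2$.

Only $O(1)$ monomials with a repeated index involve $k$, and each contributes $O(t^2/L^2)$. By \eqref{eq:coef}, the monomials with three equal signs contribute
\[
\lesssim L^{-2}\sum_{\substack{p+q+k=0\\|p|,|q|\le2R}}\frac{\omega(k)\omega(p)\omega(q)}{(\omega(k)+\omega(p)+\omega(q))^2}\lesssim1.
\]
With $\mathcal R_t=\Gamma^2\mathcal N\,t\varphi(t\Omega)$, we conclude that
\begin{equation}\label{eq:S}
\frac{\mathscr S(t,k)}t=\frac2{L^2}\sum_p\big[\mathcal R_t(p,k-p)-2\mathcal R_t(k,p)\big]+O(t^{-1}).
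\end{equation}

In both terms, the factor $\Gamma^2\mathcal N$ is a continuous, compactly supported function of $(k,p)$, and it is $O(\omega(k))$. We also have $|\varphi|+|\varphi'|\lesssim\la x\ra^{-2}$. By Lemma \ref{lem:count}, the integral of $t\la t\Omega\ra^{-2}$ over bounded $p$ is $O(1/|k|)$, and so is the normalized lattice sum. Hence the sum in \eqref{eq:S} and $\mathcal K(\nin)(k)$ are both $O(|k|^{1/2})$. It thus suffices to prove uniform convergence for $k$ in compact subsets of $\R^2\setminus\{0\}$.

On a lattice cell, $t\Omega$ varies by $O(t/L)=o(1)$ and $\Gamma^2\mathcal N$ varies by $o(1)$. So we may replace $L^{-2}\sum_p$ by $(2\pi)^{-2}\int\dd p$. The phase $\Omega(k,p)$ has no critical point in $p$. The only critical point of $\Omega(p,k-p)$ is $p=k/2$, where its value is $(1-2^{-1/2})\omega(k)\ne0$. Both phases are $C^1$. By the coarea formula, $\int\Gamma^2\mathcal N\delta(\Omega-s)\dd p$ is therefore continuous at $s=0$, uniformly for such $k$. Since $t\varphi(t\,\cdot)$ is an approximate identity of mass $2\pi$, the right side of \eqref{eq:S} equals $\mathcal K(\nin)(k)+o(1)$. Theorem \ref{thm:random} is proved. \qed

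\section{The Energy Inequality}\label{sec:energy}

We now prove Theorem \ref{thm:energy}. Put $\varrho=\lambda^N$. The difference $W=P_{\le M}W$ is smooth and solves
\begin{equation}\label{eq:W}
\partial_tW=JP_{\le M}\big(F(U)-F(V)+Jr\big),\qquad W(0)=0.
\end{equation}
By \eqref{eq:V}, $\|\partial^\beta V\|_5\le L^2$. When $m_{10}\le L^{-C_1}$, the segment from $V$ to $U$ stays at distance $\gtrsim1$ from $\partial\mathcal O$.

\subsection{Differentiating the equation}
Apply the chain rule to $\partial^\beta F(U)$ and $\partial^\beta F(V)$, substitute $U=V+W$, and subtract. Write each difference $d^pF(U)-d^pF(V)$ as an integral of $d^{p+1}F[W,\dots]$. We obtain a sum of multilinear terms in derivatives of $V$ and $W$, of total order $|\beta|$. Each term has at least one factor coming from $W$.

At $t=0$ we estimate these terms by \eqref{eq:F0}. Induction on $j$ in \eqref{eq:W} gives $\|\partial_t^jW(0)\|_{61-5j}\le L^C\varrho$ for $j\le10$, provided $N$ is so large that these bounds are at most one. Hence
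\begin{equation}\label{eq:init}
m_{10}(0)\le L^C\varrho.
\end{equation}

Now assume $m_{10}=m_{10}(t)\le L^{-C_1}$, and let $|\beta|\le11$. In each term we place the factor of $W$ of highest order in $H^{3/4}$, using \eqref{eq:F1} and the symmetry of $d^pF$. Any other factor of $W$ has order at most five, so it is $O(m_{10})$ in $H^5$. Write $S=S(U)$ and $\dot S=\partial_t[S(U)]$. With errors measured in $H^{-3/4}$, we get $F(U)-F(V)=O(L^Cm_0)$ and
\begin{align}
\partial^\beta\big(F(U)-F(V)\big)&=S\,\partial^\beta W+O(L^Cm_{|\beta|-1}),\qquad1\le|\beta|\le10,\label{eq:ch1}\\
\partial_t^{11}\big(F(U)-F(V)\big)&=S\,\partial_t^{11}W+11\,\dot S\,\partial_t^{10}W+O(L^Cm_9).\label{eq:ch2}
\end{align}
It follows that
\begin{equation}\label{eq:neg}
\|\partial^\beta W\|_{-3/4}\le L^C(m_{|\beta|-1}+\varrho),\qquad1\le|\beta|\le10.
\end{equation}
This is immediate if $\partial^\beta$ contains a space derivative, and follows from \eqref{eq:W} otherwise.

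\subsection{The gain of half a derivative}
If $C_1$ is large enough, then for all real $w$,
\begin{align}
\la Sw,w\ra&\ge c\|w\|_{3/4}^2-L^C\|w\|_{1/4}^2,\label{eq:coer}\\
|\la\dot Sw,w\ra|&\le L^{-\theta}T^{-1}\|w\|_{3/4}^2+L^C\|w\|_{3/4}\|w\|_{1/4},\label{eq:gain}
\end{align}
with $c>0$ absolute. Indeed, by Lemma \ref{lem:hol}, replacing $U$ by $V$ changes $S$ and $\dot S$ by at most $L^Cm_{10}\le L^{-2}$ in $\mathcal L(H^{3/4},H^{-3/4})$. By the same lemma, terms involving $P_{\le1}w$ are at most $L^C\|w\|_{3/4}\|w\|_{1/4}$. On frequencies $|k|>1$, Lemma \ref{lem:band}(2) gives
\[
S(V)=\omega^{1/2}\big(I+O(\mu)\big)\omega^{1/2},\qquad
\partial_t[S(V)]=S_1(\partial_tV)+\omega^{1/2}O(L^\theta\mu^2)\,\omega^{1/2}.
\]
We conclude using Lemma \ref{lem:band}(3) and $L^\theta\mu^2T\le L^{-7\theta}$.

\subsection{Proof of Theorem \ref{thm:energy}}
Set
\[
b=\sup_{[0,t]}\sum_{|\beta|=10}\|\partial^\beta W\|_{1/4}+m_9+\varrho.
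\]

\emph{Step 1: time derivatives.} Let $w=\partial_t^{10}W$. By \eqref{eq:W}, \eqref{eq:ch1} and \eqref{eq:ch2},
\[
\partial_tw=JP_{\le M}(Sw+f),\qquad\|f\|_{-3/4}+\|\partial_tf-10\,\dot Sw\|_{-3/4}\le L^Cb.
\]
Since $J$ is antisymmetric, $\la Sw+f,\partial_tw\ra=0$. Therefore
\[
\frac{\mathrm d}{\mathrm dt}\Big(\frac12\la Sw,w\ra+\la f,w\ra\Big)=\frac{21}2\la\dot Sw,w\ra+O\big(L^Cb\|w\|_{3/4}\big).
\]
Integrate in time, and use \eqref{eq:init}, \eqref{eq:coer}, \eqref{eq:gain} and $T\le L$. The quantity $Y=\sup_{[0,t]}\|w\|_{3/4}$ satisfies $Y^2\lesssim L^{-\theta}Y^2+L^CbY+L^Cb^2$. Hence $Y\le L^Cb$.

\emph{Step 2: mixed derivatives.} Let $|\beta|=10$, and suppose that $\partial^\beta$ contains a space derivative. Pair the $\partial^\beta$ derivative of \eqref{eq:W} with $J\partial^\beta W$. By \eqref{eq:ch1} and \eqref{eq:coer},
\[
\|\partial^\beta W\|_{3/4}\lesssim\|\partial_t\partial^\beta W\|_{-3/4}+L^Cb.
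\]
Now $\partial_t\partial^\beta=\partial_{x_i}\partial^{\beta'}$ for some $i$ and some $|\beta'|=10$. So the first term on the right is at most $b$. Together with Step 1, this gives $m_{10}\le L^Cb$.

\emph{Step 3: interpolation.} Write $\bar m_j=m_j+\varrho$. Interpolate $H^{1/4}$ between $H^{3/4}$ and $H^{-3/4}$, and $H^{3/4}$ between $H^{7/4}$ and $H^{-3/4}$. By \eqref{eq:neg},
\[
b\le L^C\bar m_{10}^{2/3}\bar m_9^{1/3},\qquad
\bar m_j\le L^C\bar m_{10}^{3/5}\bar m_{j-1}^{2/5}\quad(1\le j\le9).
\]
Also $\bar m_0\lesssim\bar m_{10}^{3/7}(\sup\|W\|_0+\varrho)^{4/7}$. Combining these inequalities, we obtain
\[
\bar m_{10}\le L^C\bar m_{10}^{1-\vartheta}\Big(\sup_{[0,t]}\|W\|_0+\varrho\Big)^\vartheta
\]
with an absolute $\vartheta>0$. The theorem follows. \qed

\section{Proof of the Main Result: Theorem \ref{thm:main}}\label{sec:main}

Fix $D_1\ge1$, independent of $L$, such that
\begin{equation}\label{eq:D1}
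D_1^{3/2}\ge\|J\omega\|_{X_D\to X_D}.
\end{equation}
Let $E$ be the event on which \eqref{eq:V} and Proposition \ref{prop:Phi} hold. We work on $E$, with $M\ge\max\{D,D_2+NR\}$.

\subsection{The $L^2$ estimates}
Assume $t\le T$ and $m_{10}=m_{10}(t)\le L^{-C_1}$. By \eqref{eq:W} and \eqref{eq:F0}, on $[0,t]$ we have
\begin{equation}\label{eq:lin}
\partial_tW=JP_{\le M}S(V)W+f,\qquad\|f\|_0\le L^C(\varrho+m_{10}^2).
\end{equation}

\begin{lemma}\label{lem:low}
On $[0,t]$ we have $\|P_{\le D_1}W\|_0\le L^C(\varrho+m_{10}^2)$.
\end{lemma}

\begin{proof}
Let $e=P_{\le D_2}e$ be independent of time. Since $S(V)$ is symmetric and $P_{\le M}\Phi e=\Phi e$,
\[
\frac{\mathrm d}{\mathrm dt}\la JW,\Phi e\ra=\la Jf,\Phi e\ra+\big\la JW,(\partial_t\Phi-JS(V)\Phi)e\big\ra.
\]
By \eqref{eq:Phi1}, \eqref{eq:Phi2} and $W(0)=0$, for $t'\le t$ we get
\[
|\la JW(t'),\Phi(t')e\ra|\le L^C(\varrho+m_{10}^2)\|e\|_0.
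\]
Given a unit vector $e'=P_{\le D_1}e'$, choose $e=-J\Phi(t')^TJe'$. Then $e=P_{\le D_2}e$ and $\|e\|_0\le L^C$. By \eqref{eq:Phi3}, $\|\Phi(t')e-e'\|_0\le L^C\varrho$. Taking the supremum over $e'$ proves the lemma.
\end{proof}

\begin{lemma}\label{lem:high}
On $[0,t]$ we have $\|(I-P_{\le D_1})W\|_0\le L^C(\varrho+m_{10}^2)$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the projection onto $D_1<|k|\le M$. All operators in this proof act on the finite-dimensional space $\Pi L^2$, and we write $K$ for $\Pi K\Pi$. For $U\in X_D$ with $\nn U<L^{-\theta}$, put
\[
\Sigma(U)=\Pi S(U)\Pi=\omega^{1/2}(I+K(U))\omega^{1/2}.
\]
By \eqref{eq:F0}, $\|S(V)P_{\le D_1}W\|_0\le L^C\|P_{\le D_1}W\|_0$. So, by \eqref{eq:lin} and Lemma \ref{lem:low}, the function $w=\Pi W$ solves
\begin{equation}\label{eq:w}
\partial_tw=J\Sigma(V)w+f',\qquad\|f'\|_0\le L^C(\varrho+m_{10}^2).
\end{equation}

\emph{Step 1: the adapted wave action.} Define
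\[
\mathcal A(U)=-\frac1\pi\,\mathrm{p.v.}\!\int_\R J(\Sigma(U)+sJ)^{-1}J\dd s.
\]
Let $Q_s=(I+sJ\omega^{-1})^{-1}$. Then $\|Q_s\|\le1$, $Q_s^*=Q_{-s}$, and
\begin{equation}\label{eq:sq}
\int_\R\|Q_s\omega^{-1/2}u\|_0^2\dd s=\pi\|u\|_0^2.
\end{equation}
When $K=0$ we have $(\Sigma+sJ)^{-1}=(\omega-sJ)(\omega^2+s^2)^{-1}$, so $\mathcal A(0)=I$. In general, the resolvent identity gives
\begin{equation}\label{eq:A}
\mathcal A=I+\frac1\pi\int_\R J\omega^{-1/2}Q_s\,K(I+Q_sK)^{-1}\,Q_s\omega^{-1/2}J\dd s.
\end{equation}
By \eqref{eq:sq} and the Cauchy--Schwarz inequality, $\|\mathcal A-I\|\le\|K\|/(1-\|K\|)\lesssim\nn U$. As $\mathcal A$ is holomorphic, we also have $\|d\mathcal A\|\lesssim1$ and $\|d^2\mathcal A\|\lesssim L^\theta$ for $\nn U\le\frac12L^{-\theta}$.

The operator $\mathcal A$ is symmetric, since transposition changes $s$ to $-s$. For $Z=(\Sigma+sJ)^{-1}$ we have $JZ\Sigma=J-sJZJ=\Sigma ZJ$. Hence
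\[
\mathcal AJ\Sigma=\Sigma J\mathcal A.
\]
Thus $J\Sigma(V)w$ does not contribute to the derivative of $\la\mathcal A(V)w,w\ra$. Let $\mathcal A_1=d\mathcal A(0)$. By \eqref{eq:V},
\begin{equation}\label{eq:dA}
\frac{\mathrm d}{\mathrm dt}\la\mathcal A(V)w,w\ra=\la\mathcal A_1(J\omega V)w,w\ra+O\big(L^\theta\mu^2\|w\|_0^2+\|w\|_0\|f'\|_0\big).
\end{equation}

\emph{Step 2: the normal form.} We first show that $\mathcal A_1(U)$ anticommutes with $J$. In the linear term of \eqref{eq:A}, split $K$ into its parts commuting and anticommuting with $J$. Between the eigenspaces $\omega=a$ and $\omega=a'$, the commuting part is multiplied by a multiple of
\[
\int_\R(a+sJ)^{-1}(a'+sJ)^{-1}\dd s.
\]
This vanishes, because on each eigenspace $J=\pm i$ both poles lie in the same half-plane. The claim follows.

Let $\mathcal Y$ be the space of real symmetric operators which anticommute with $J$. It is preserved by $Y\mapsto JY$, and by
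\[
\mathcal DY=\int_0^\infty e^{-s\omega}Ye^{-s\omega}\dd s.
\]
We have $\omega(\mathcal DY)+(\mathcal DY)\omega=Y$, and
\begin{equation}\label{eq:D}
\|\mathcal DY\|\le\tfrac12D_1^{-3/2}\|Y\|,\qquad\|\omega^{1/2}(\mathcal DY)\omega^{1/2}\|\le\tfrac12\|Y\|.
\end{equation}
The second bound follows from $\int_0^\infty\|\omega^{1/2}e^{-s\omega}u\|_0^2\dd s=\frac12\|u\|_0^2$.

Consider the following equation for a linear map $\mathcal C$ from the real elements of $X_D$ to $\mathcal Y$:
\[
\mathcal C(U)=-\mathcal D\big[J(\mathcal C+\mathcal A_1)(J\omega U)\big].
\]
By \eqref{eq:D1} and \eqref{eq:D}, the right side is a contraction in $\mathcal C$, with constant $\frac12$. The solution satisfies
\[
\|\mathcal C(U)\|+\|\widetilde{\mathcal C}(U)\|\lesssim\nn U,\qquad\text{where}\quad\widetilde{\mathcal C}=\omega^{1/2}\mathcal C\omega^{1/2}.
\]
Since $\mathcal C(U)$ anticommutes with $J$, the equation says that
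\begin{equation}\label{eq:hom}
\mathcal C(J\omega U)+\mathcal C(U)J\omega-\omega J\mathcal C(U)=-\mathcal A_1(J\omega U).
\end{equation}

\emph{Step 3: the remainder loses no derivatives.} Both $K$ and $\widetilde{\mathcal C}$ are covariant under translations. Hence
\[
[\partial_{x_i},K(V)]=dK(V)[\partial_{x_i}V],\qquad[\partial_{x_i},\widetilde{\mathcal C}(V)]=\widetilde{\mathcal C}(\partial_{x_i}V).
\]
So $K(V)$ and $\widetilde{\mathcal C}(V)$ have norm $O(\mu)$ on $L^2$ and on $H^1$. By symmetry and interpolation, the same is true on $H^{-3/4}$. Consequently
\[
\mathcal C(V)J(\Sigma(V)-\omega)=\omega^{-1/2}\,\widetilde{\mathcal C}(V)JK(V)\,\omega^{1/2}
\]
has norm $O(\mu^2)$ on $L^2$. Using \eqref{eq:w}, \eqref{eq:hom} and \eqref{eq:V}, we find
\[
\frac{\mathrm d}{\mathrm dt}\la\mathcal C(V)w,w\ra=-\la\mathcal A_1(J\omega V)w,w\ra+O\big(\mu^2\|w\|_0^2+\|w\|_0\|f'\|_0\big).
\]
Add this to \eqref{eq:dA}. The form $\la(\mathcal A+\mathcal C)(V)w,w\ra$ equals $(1+O(\mu))\|w\|_0^2$, and $w(0)=0$. Therefore
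\[
\sup_{[0,t]}\|w\|_0^2\lesssim L^\theta\mu^2T\sup_{[0,t]}\|w\|_0^2+T\sup_{[0,t]}\|w\|_0\,\sup_{[0,t]}\|f'\|_0.
\]
Since $L^\theta\mu^2T\le L^{-7\theta}$ and $T\le L$, the lemma follows.
\end{proof}

\subsection{The well-posedness of \eqref{WW}}
We may assume $A\ge5\gamma+1$.

\begin{proposition}[Bootstrap]\label{prop:boot}
If $N$ is large in terms of $\delta$ and $A$, and $L$ is large, then on $E$ the solution of \eqref{eq:gal} exists on $[0,T]$ and $m_{10}(T)\le L^{-A}$, uniformly in $M$.
\end{proposition}

\begin{proof}
By Theorem \ref{thm:energy} and Lemmas \ref{lem:low} and \ref{lem:high}, there is an absolute $C_3\ge C_2$ such that
\[
m_{10}(t)\le L^{-C_1}\quad\Longrightarrow\quad m_{10}(t)\le L^{C_3}\big(\varrho+m_{10}(t)^2\big).
\]
Since $\varrho\le L^{-4\theta N}$, we can fix $N$ so that $\varrho\le L^{-A-C_1-2C_3-1}$. Then $m_{10}(t)\le3L^{C_3}\varrho$ implies $m_{10}(t)\le2L^{C_3}\varrho$. The latter bound holds at $t=0$, and by continuity it persists as long as the solution exists in $[0,T]$. It keeps $U$ in a compact subset of $\mathcal O\cap P_{\le M}L^2$. So the ordinary differential equation \eqref{eq:gal} can be solved up to time $T$.
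\end{proof}

Let $M\to\infty$ with $L$ fixed. By the Arzel\`a--Ascoli theorem, a subsequence converges in $C([0,T];H^{10})$. By Lemma \ref{lem:hol}, the limit $U$ solves \eqref{WW}, and
\begin{equation}\label{eq:close}
\sup_{[0,T]}\|U-V\|_{10}\lesssim L^{C_3}\varrho\le L^{-A-C_1-1}.
\end{equation}
Together with \eqref{eq:V}, this gives \eqref{eq:small}.

For uniqueness, suppose that another solution $U'$ in the same class agrees with $U$ at some time. Near that time, $Z=U'-U$ solves $\partial_tZ=J\bar SZ$, where $\bar S=\int_0^1S(U+sZ)\dd s$. The operator $\bar S$ satisfies \eqref{eq:coer}, and it is $C^1$ in time with values in $\mathcal L(H^{3/4},H^{-3/4})$. For large $C$, the quantity $\la\bar SZ,Z\ra+L^C\|Z\|_{-3/4}^2$ controls $\|Z\|_{3/4}^2$. Its derivative is at most a constant, depending on $L$ and $U'$, times $\|Z\|_{3/4}^2$. Gronwall's inequality gives $Z=0$. In particular the whole Galerkin sequence converges, so $U$ is measurable.

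\subsection{The derivation of WKE}
The event $E$ has overwhelming probability. By Proposition \ref{prop:tree} and \eqref{eq:hyper}, $\E|\widehat z_V(t,k)|^4\lesssim\eps^4$. On $E$, \eqref{eq:close} gives $|\widehat z-\widehat z_V|\le L^{-A}$. Therefore
\[
\Big|\E\big[\mathbf 1_E|\widehat z(t,k)|^2\big]-\E|\widehat z_V(t,k)|^2\Big|\lesssim\eps L^{-A}+L^{-2A}+\eps^2\,\mathbf P(E^c)^{1/2}=o(\eps^4).
\]
The expansion \eqref{eq:kin} now follows from Theorem \ref{thm:random}. This completes the proof of Theorem \ref{thm:main}. \qed

\end{document}
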